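\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BP}{\mathbf P}
\newcommand{\BA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\Kb}{\overline K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title[Rationality of character varieties]
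{Rationality of character varieties of punctured surfaces, spectral curves and separated coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Character varieties, Rationality, Deligne--Simpson problem, Spectral curves, Symplectic structure}

\begin{abstract}
We study the variety $\cR$ of irreducible $GL_n$-local systems on a punctured surface whose local monodromies lie in given conjugacy classes, defined over a field $K$ of characteristic zero. For the sphere we prove, with no hypothesis on eigenvalues or Jordan forms, that $\cR$ is birational to a relative Picard variety over a linear system on a rational surface. It follows that $\cR$ is always unirational over $K$, and rational over $K$ when the multiplicities of the classes are coprime. Both conclusions extend to every genus for generic classes which are not all scalar. No local monodromy is required to be regular. For the sphere we also obtain a Lagrangian fibration on $\cR$ and, in the coprime case, separated coordinates for its symplectic form.
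\end{abstract}

\maketitle

\section{Introduction}

\subsection{The purpose}

Our subject is the birational geometry of the moduli spaces of local systems on a punctured surface with prescribed local monodromies.

For bundles on a curve there is a well-known principle: the moduli space with fixed determinant is rational when the discrete invariants are coprime. This was proved for vector bundles in \cite{KS}, and for parabolic bundles in \cite{BY}, \cite{Ho}. The Riemann--Hilbert correspondence is transcendental, so it carries no such information to local systems. On that side, rationality is known in the following situations.
\begin{itemize}
\item The two-dimensional spaces attached to the affine Dynkin diagrams are affine del Pezzo surfaces \cite{EOR}.
\item If all the classes are regular semisimple and general, one has the coordinates of Fock and Goncharov \cite{FG}.
\item If the classes are generic and semisimple and one of them is regular, the decompositions of Mellit \cite{Me} and Su \cite{Su} provide a dense torus.
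\item The variety of all $GL_n$-representations of a closed surface group, not divided by conjugation, is rational \cite{RBC}.
\end{itemize}
The second and third constructions start from the complete flag supplied by a regular class. To our knowledge the following questions have been open in general.
$$
\fbox{\begin{tabular}{ll}
$\bullet$ & Is the moduli space rational whenever the multiplicities are coprime?\\
$\bullet$ & What happens for special eigenvalues and for Jordan blocks?\\
$\bullet$ & Can it be parametrized over the field of definition of the classes?
\end{tabular}}
$$
We answer them for arbitrary classes on the sphere, and for generic classes in every genus.

\subsection{Framework}

Let $K$ be a field of characteristic $0$. Let $\bC=(C_1,\dots,C_k)$, $k\ge1$, be the conjugacy classes of $k$ elements of $GL_n(K)$, regarded as $K$-varieties, and assume $\prod_i\det C_i=1$. For $g\ge0$ let $\cU_g(\bC)$ be the variety of absolutely irreducible solutions of
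\begin{equation}\label{eq:rel}
[A_1,B_1]\cdots[A_g,B_g]\,M_1\cdots M_k=1,\qquad A_j,B_j\in GL_n,\quad M_i\in C_i .
\end{equation}
The left hand side, as a map to $SL_n$, is smooth at every irreducible tuple, because a matrix orthogonal to the image of its differential commutes with the tuple. The variety $\cU_g(\bC)$ is a principal $PGL_n$-bundle over the \emph{character variety}
$$
\cR_g(\bC)=\cU_g(\bC)/PGL_n ,
$$
which is therefore empty or smooth of pure dimension
\begin{equation}\label{eq:p}
2p=(2g-2)n^2+\sum_i\dim C_i+2 .
\end{equation}

\begin{Definition}\label{def:index}
\begin{enumerate}
\item The \emph{index} $h(\bC)$ is the greatest common divisor of the integers $\dim\ker f(M_i)$, where $f\in K[x]$, $1\le i\le k$ and $M_i\in C_i$.
\item We call $\bC$ \emph{generic} if, for $0<n'<n$, there is no way to choose $n'$ eigenvalues of each $C_i$, counted with multiplicity, with total product $1$.
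\end{enumerate}
\end{Definition}

For semisimple classes with eigenvalues in $K$, the index is the greatest common divisor of the multiplicities of all the eigenvalues.

\subsection{Main results}

\subsubsection{Rationality and unirationality}

\begin{Theorem}[Cf.\ \S\ref{sec:rat}]\label{thm:sphere}
Let $\bC$ be arbitrary and assume that $\cR_0(\bC)$ is not empty.
\begin{enumerate}
\item $\cR_0(\bC)$ is geometrically irreducible. In particular it is a point if $p=0$.
\item If $h(\bC)=1$, then $\cR_0(\bC)$ and $\cU_0(\bC)$ are rational over $K$.
\item If $p\ge1$, then $\cR_0(\bC)$ and $\cU_0(\bC)$ are unirational over $K$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Cf.\ \S\ref{sec:genus}]\label{thm:genus}
Let $g\ge1$. Assume that $\bC$ is generic and that some $C_i$ is not scalar. Then $\cR_g(\bC)$ is unirational over $K$, and it is rational over $K$ if $h(\bC)=1$.
\end{Theorem}

Theorem \ref{thm:genus} is deduced from Theorem \ref{thm:sphere} over a function field. Thus non-closed fields are needed even for the statement over $\mathbb C$.

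\subsubsection{Spectral curves and the symplectic structure}

For $g=0$ we fix general $t_1,\dots,t_k\in K^\times$ and attach to a solution $M=(M_i)$ the matrix polynomial
\begin{equation}\label{eq:P}
P(z)=(z-t_1M_1)(z-t_2M_2)\cdots(z-t_kM_k).
\end{equation}
The curves $\det(w-P(z))=0$ lift to a linear system $|\cL|$ on a rational surface $S$ with function field $K(z,w)$. This gives the \emph{spectral map} $s:\cR_0(\bC)\to|\cL|$. Let $\omega$ be the natural symplectic form of $\cR_0(\bC)$.

\begin{Theorem}[Cf.\ Theorem \ref{thm:pic} and \S\ref{sec:symp}]\label{thm:spectral}
Assume that $\cR_0(\bC)$ is not empty.
\begin{enumerate}
\item We have $|\cL|\simeq\BP^p$, and the general member is integral of arithmetic genus $p$. The variety $\cR_0(\bC)$ is birational over $|\cL|$ to the relative Picard variety of degree $p-1$.
\item The general fiber of $s$ is Lagrangian for $\omega$.
\item If $h(\bC)=1$, there is a birational map $\cR_0(\bC)\dashrightarrow\Sym^pS$, written $M\mapsto\{(z_a,w_a)\}_{a=1}^p$. If moreover $p\ge2$, then for some $c\in K^\times$
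$$
\omega=c\sum_{a=1}^p\frac{dz_a}{z_a}\wedge\frac{dw_a}{w_a}.
$$
\end{enumerate}
\end{Theorem}

\subsubsection{Rational solutions}

The Deligne--Simpson problem asks when $\cU_0(\bC)$ has a complex point. Its answer is given in terms of roots in \cite{CBS}, \cite{CBH}, \cite{Sh1}. Rational points are dense in a unirational variety, and smooth rational varieties satisfy weak approximation. So Theorem \ref{thm:sphere} has the following consequence.

\begin{Corollary}
Let $g=0$ and $p\ge1$. If \eqref{eq:rel} has an irreducible solution over $\Kb$, then the solutions with entries in $K$ are Zariski dense in $\cU_0(\bC)$. If in addition $K$ is a number field and $h(\bC)=1$, they are dense in $\prod_v\cU_0(\bC)(K_v)$ for every finite set of places $v$.
\end{Corollary}

\begin{Remark}
The condition $h(\bC)=1$ cannot be omitted from Theorem \ref{thm:sphere}, (2). Take $K=\mathbb R$ and four generic elliptic classes in $SL_2(\mathbb R)$, so that $h(\bC)=2$. Then $\cR_0(\bC)$ is the complement of three real lines in a smooth cubic surface. For suitable traces its real locus has a compact component \cite{BG}. The real locus of the cubic is then disconnected, so the surface is not rational over $\mathbb R$. For $K=\mathbb C$ and $h(\bC)>1$ we prove unirationality only, and do not decide rationality.
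\end{Remark}

\subsection{Related works}

The passage from matrix polynomials to line bundles on spectral curves is classical \cite{BNR}, \cite{Be}, and so is their factorization theory \cite{GLR}. The comparison of a relative Jacobian with a symmetric product of a surface is the geometric form of Sklyanin's separation of variables; see \cite{Hu}.

The closest earlier work is that of Rains \cite{R1}, \cite{R2} on sheaves on anticanonical rational surfaces. Lemma \ref{lem:elm} is his minimal lift, and rationality results for moduli of sheaves with integral support are part of his theory. For $k=3$ a solution of \eqref{eq:rel} on the sphere amounts to a determinantal representation of a plane curve, so that case already lies in his framework. We also use Mukai's $2$-form \cite{Mu}. The isotropy argument of \S\ref{sec:fiber} is modelled on the one for the global nilpotent cone \cite{Gi}, and the estimate of \S\ref{sec:integral} on the study of linear systems on $K3$ surfaces \cite{SD}.

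What we add is the use of \eqref{eq:P} to turn irreducible solutions with any number of punctures into stable sheaves, the proof that the general spectral curve is integral for all eigenvalues, the comparison of the symplectic forms, and the passage to higher genus. Theorem \ref{thm:sphere}, (1) is not new. It is due to \cite{HLR}, \cite{Le} for generic classes and to Shu \cite{Sh2} in general, and here it comes out of the proof.

\section{Matrix polynomials and sheaves on a ruled surface}\label{sec:poly}

In \S\S\ref{sec:poly}--\ref{sec:symp} we take $g=0$, write $\cU=\cU_0(\bC)$ and $\cR=\cR_0(\bC)$, and assume $\cR\ne\emptyset$. Constructions are made over $K$. Points, curves and individual sheaves are taken over $\Kb$ unless we say otherwise.

\subsection{The polynomial $P(z)$}

Let $\Xi_i\subset\Kb^\times$ be the set of eigenvalues of $C_i$. We choose $t_1,\dots,t_k\in K^\times$ subject to two conditions.
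\begin{enumerate}
\item[(T1)] The sets $t_i\Xi_i$ are pairwise disjoint.
\item[(T2)] If $0\ne(a_i)\in\mathbb Z^k$ and $|a_i|\le n$, then $\prod t_i^{a_i}$ is not a product of at most $kn$ elements of $\bigcup\Xi_i$, repetitions being allowed.
\end{enumerate}
These exclude finitely many hypersurfaces, so a choice exists. The polynomial \eqref{eq:P} is monic of degree $k$, and by \eqref{eq:rel} its constant term is the scalar
$$
P(0)=\tau:=(-1)^kt_1\cdots t_k .
$$

\begin{Lemma}\label{lem:unique}
Let $R$ be a field containing $K$, or the ring of dual numbers over such a field. A point $M\in\cU(R)$ is determined by $P(z)$.
\end{Lemma}

\begin{proof}
Write two factorizations as $P=Q\cdot(z-N)=Q'\cdot(z-N')$, with $N=t_kM_k$ and $N'=t_kM'_k$. Then $(z-N')(z-N)^{-1}=Q'^{-1}Q$. The finite poles of the left side lie in $t_k\Xi_k$, and by (T1) those of the right side lie outside it. So both sides are polynomial. Their value at $\infty$ is $1$, hence $N=N'$ and $Q=Q'$. Now repeat with $Q$.
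\end{proof}

\begin{Lemma}\label{lem:invariant}
For $M\in\cU$, no subspace $0\ne V'\subsetneq V=\Kb{}^n$ is preserved by $P(z)$ for all $z$.
\end{Lemma}

\begin{proof}
Suppose $V'$ is preserved. Put $n'=\dim V'$ and $P'=P|_{V'}$. The polynomial $\det P'$ is monic of degree $kn'$ and divides $\det P$. Let $d_i\le n$ be the number of its roots in $t_i\Xi_i$, with multiplicity. Since $\det P'(0)=\tau^{n'}$, the number $\prod t_i^{n'-d_i}$ is a product of $kn'$ eigenvalues. By (T2), $d_i=n'$ for all $i$.

Write $P=Q\cdot(z-N)$ as above. Let $\Lambda\subset\Kb(z)$ be the ring of functions regular on $t_k\Xi_k$. We identify $\Kb(z)/\Lambda$ with the space of functions which vanish at $\infty$ and have poles only in $t_k\Xi_k$. The matrix $Q$ is invertible over $\Lambda$, so
$$
P^{-1}(V\otimes\Lambda)/(V\otimes\Lambda)=\{(z-N)^{-1}v\mid v\in V\}.
$$
This space contains $P'^{-1}(V'\otimes\Lambda)/(V'\otimes\Lambda)$, which has dimension $d_k=n'$ and consists of functions with values in $V'$. Now $(z-N)^{-1}v=\sum_{j\ge0}z^{-j-1}N^jv$ has values in $V'$ only if $N^jv\in V'$ for all $j\ge0$. Hence the largest $N$-invariant subspace of $V'$ has dimension $n'$, that is, $M_k$ preserves $V'$.

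Then $Q$ preserves $V'$, and $\det Q|_{V'}$ has $n'$ roots in each $t_i\Xi_i$ with $i<k$. Repeating the argument, we find that every $M_i$ preserves $V'$. This contradicts irreducibility.
\end{proof}

\subsection{The sheaf $F_0$}

Let $\pi:S_0\to\BP^1$ be the Hirzebruch surface which compactifies the total space of $\cO(k)$. We use the coordinate $z$ on the base and the fiber coordinate $w$, replaced by $w/z^k$ near $z=\infty$. Let $\Delta_0$ and $\Delta_\infty$ be the sections $w=0$ and $w=\infty$, so that $\Delta_0^2=k$. The form
$$
\theta=\frac{dz}{z}\wedge\frac{dw}{w}
$$
has divisor $-D_0$, where $D_0=\Delta_0+\Delta_\infty+\{z=0\}+\{z=\infty\}$.

Put $W=\pi^*\cO(-1)^{\oplus n}$ and $V_0=\pi^*\cO(-k-1)^{\oplus n}(-\Delta_\infty)$. For $M\in\cU$ define $F_0$ by
\begin{equation}\label{eq:F0}
0\lra V_0\xrightarrow{\ \beta_0=w-P(z)\ }W\lra F_0\lra0 .
\end{equation}
The support of $F_0$ misses $\Delta_\infty$. The functor $\pi_*$ identifies coherent sheaves whose support misses $\Delta_\infty$ with pairs $(E,E\to E(k))$ on $\BP^1$, the map being multiplication by $w$ (cf.\ \cite{BNR}). The pair attached to $F_0$ is $(\cO(-1)^{\oplus n},P)$.

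We call a pure one-dimensional sheaf $G$ \emph{stable} if $\chi(G)=0$ and $\chi(G')<0$ for every subsheaf $0\ne G'\subsetneq G$. As usual, a nonzero map between stable sheaves is an isomorphism.

\begin{Proposition}\label{prop:F0}
The sheaf $F_0$ is stable. It determines $M$ up to conjugation, and this remains true over the dual numbers.
\end{Proposition}

\begin{proof}
A subsheaf of $\cO(-1)^{\oplus n}$ is a sum of line bundles of degree at most $-1$. So it has $\chi\le0$, with equality only if it is $V'\otimes\cO(-1)$ for a subspace $V'$. Stability now follows from Lemma \ref{lem:invariant}. Automorphisms of $\cO(-1)^{\oplus n}$ are constant matrices, so $F_0$ determines $P$ up to conjugation. The second assertion follows from Lemma \ref{lem:unique}.
\end{proof}

\section{Elementary transformations and construction of the spectral map}\label{sec:lift}

\subsection{One blowing-up}

\begin{Lemma}\label{lem:elm}
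Let $x$ be a smooth point of a curve $D'$ on a smooth surface. Let $\beta:V\to W$ be a map of vector bundles of equal rank, and suppose that
$$
\coker(\beta|_{D'})_x\simeq\bigoplus_{a=1}^m\cO_{D',x}/\mathfrak m_x^{\,r_a},\qquad r_a\ge1 .
$$
Let $\sigma$ be the blowing-up of $x$, with exceptional curve $E$. Let $V^+\subset\sigma^*V(E)$ consist of the sections whose polar part lies in $\ker\beta(x)\otimes\cO_E(E)$. Then $V^+$ is locally free, $\beta$ extends to $\beta^+:V^+\to\sigma^*W$, and:
\begin{enumerate}
\item $R\sigma_*V^+=V$;
\item $\operatorname{div}\det\beta^+=\sigma^*\operatorname{div}\det\beta-mE$;
\item on the strict transform of $D'$, the exponents $r_a$ are replaced by $r_a-1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose frames near $x$ in which $\beta|_{D'}$ is diagonal, with the vanishing entries in the first $m$ places. Then $\ker\beta(x)$ is spanned by the first $m$ vectors $v_1,\dots,v_m$ of the frame of $V$. Dividing these by a local equation of $E$ gives a frame of $V^+$. Since $\beta(v_a)$ vanishes at $x$ for $a\le m$, the map $\beta^+$ is regular. This description gives (2). It gives (3) because $E$ is transversal to the strict transform. Finally $V^+/\sigma^*V\simeq\cO_E(-1)^{\oplus m}$ has no cohomology, which gives (1).
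\end{proof}

\subsection{The surface $S$ and the sheaf $F$}

For $\xi\in\Xi_i$ let $m_{i,\xi,j}$ be the number of Jordan blocks of $C_i$ with eigenvalue $\xi$ and size at least $j$. Let $l_{i,\xi}$ be the largest size. Then $\dim C_i=n^2-\sum_{\xi,j}m_{i,\xi,j}^2$.

The restriction $\beta_0|_{D_0}$ fails to be invertible only at the following smooth points of $D_0$.
\begin{itemize}
\item The points $(z,w)=(0,\tau)$ and $(z,w/z^k)=(\infty,1)$. At each of them there are $n$ exponents, all equal to $1$.
\item The points $(t_i\xi,0)$ with $\xi\in\Xi_i$. By (T1), only the factor $z-t_iM_i$ of $P$ degenerates there. So the exponents are the sizes of the Jordan blocks of $C_i$ for $\xi$.
\end{itemize}
Blow up the first two points once. Blow up $(t_i\xi,0)$ successively $l_{i,\xi}$ times, each time on the strict transform of $D_0$. Let $\sigma:S\to S_0$ be the composite, and let $D$ be the strict transform of $D_0$. On $S$ the form $\theta$ has divisor $-D$, so it trivializes $K_S$ on $S\setminus D$. Denote by $e_0,e_\infty,e_{i,\xi,j}$ the total transforms of the exceptional curves, and put
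\begin{equation}\label{eq:L}
\cL=\cO_S\Bigl(n\sigma^*\Delta_0-ne_0-ne_\infty-\sum m_{i,\xi,j}\,e_{i,\xi,j}\Bigr).
\end{equation}
By \eqref{eq:p},
\begin{equation}\label{eq:num}
\cL^2=(k-2)n^2-\sum m_{i,\xi,j}^2=2p-2,\qquad \cL\cdot e_{i,\xi,j}=m_{i,\xi,j}.
\end{equation}

We call a divisor \emph{exceptional} if $\sigma$ contracts it. The integral exceptional curves disjoint from $D$ are the curves $e_{i,\xi,j}-e_{i,\xi,j+1}$ with $j<l_{i,\xi}$, and
\begin{equation}\label{eq:exc}
\cL\cdot(e_{i,\xi,j}-e_{i,\xi,j+1})=m_{i,\xi,j}-m_{i,\xi,j+1}\ge0 .
\end{equation}

Applying Lemma \ref{lem:elm} at each blowing-up, we obtain from \eqref{eq:F0} an exact sequence
\begin{equation}\label{eq:F}
0\lra V\stackrel{\beta}{\lra}\sigma^*W\lra F\lra0
\end{equation}
in which $\beta$ is invertible along $D$. At each center the corank is independent of $M$. The kernels therefore form vector bundles on the smooth variety $\cU$, and the sheaves $F$ form a flat family whose construction commutes with base change. Treating Galois conjugate centers simultaneously, we see that $S$, $\cL$ and this family are defined over $K$.

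The \emph{spectral curve} of $M$ is $X=\operatorname{div}\det\beta$. It belongs to $|\cL|$ and is disjoint from $D$. The spectral map $s:\cR\to|\cL|$ is defined by $s(M)=X$.

\begin{Proposition}\label{prop:F}
\begin{enumerate}
\item The sheaf $F$ is pure of dimension one, its cycle is $X$, and $R\sigma_*F=F_0$. In particular $\chi(F)=0$, and $F$ determines the point of $\cR$.
\item $\End F=\Kb$.
\item The Kodaira--Spencer map $\kappa:T_M\cR\to\Ext^1(F,F)$ is bijective.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) follows from \eqref{eq:F}, Lemma \ref{lem:elm}, (1) and Proposition \ref{prop:F0}. By \eqref{eq:F} the map $\sigma^*\sigma_*F\to F$ is surjective. So $\End F$ injects into $\End F_0=\Kb$, which proves (2).

If a first order deformation of $M$ induces the trivial deformation of $F$, it induces the trivial deformation of $F_0=\sigma_*F$. By Proposition \ref{prop:F0}, $\kappa$ is injective. Since $F\otimes K_S\simeq F$, Serre duality gives $\dim\Ext^2(F,F)=1$. By Riemann--Roch, $\dim\Ext^1(F,F)=X^2+2=2p$, and (3) follows.
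\end{proof}

\begin{Lemma}\label{lem:curve}
Let $\Gamma\subset S$ be an integral curve disjoint from $D$, of arithmetic genus $\gamma$. Then $\cO_\Gamma(\Gamma)$ is the dualizing sheaf $K_\Gamma$, and we have $\Gamma^2=2\gamma-2$ and $\dim|\Gamma|=\gamma$.
\end{Lemma}

\begin{proof}
Use adjunction, the triviality of $K_S|_\Gamma$, and $H^1(S,\cO_S)=0$.
\end{proof}

\section{The Mukai form and the fibers of the spectral map}\label{sec:fiber}

Let $G$ be a flat family of sheaves on $S$, with supports disjoint from $D$, parametrized by a smooth variety $Y$. Multiplication by $\theta$ identifies $G$ with $G\otimes K_S$. The formula
\begin{equation}\label{eq:Theta}
\Theta_G(a,b)=\operatorname{tr}\bigl(\theta\cdot\kappa(a)\circ\kappa(b)\bigr)\in H^2(S,K_S)=\Kb
\end{equation}
defines a regular $2$-form on $Y$. We use the following standard properties (cf.\ \cite{Mu}, \cite[Chapter 10]{HL}).
\begin{enumerate}
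\item[(M1)] $\Theta_G$ commutes with base change. It is unchanged when $G$ is twisted by a line bundle from $S$ or from $Y$.
\item[(M2)] For an exact sequence $0\to G'\to G\to G''\to0$ of flat families, $\Theta_G=\Theta_{G'}+\Theta_{G''}$. Indeed $\theta$ and the Kodaira--Spencer classes preserve the filtration, and the trace is additive.
\item[(M3)] For the family of skyscraper sheaves $\cO_x$, $x\in S\setminus D$, the form is $\varepsilon\theta$ for a constant $\varepsilon\ne0$.
\end{enumerate}
The form $\Theta_F$ on $\cU$ descends to $\cR$. It is nondegenerate there, by Proposition \ref{prop:F}, (3) and Serre duality.

We also use the theorem of Altman, Iarrobino and Kleiman \cite{AIK}: for an integral curve $\Gamma$ on a smooth surface, line bundles are dense in the projective variety $\overline J(\Gamma)$ of torsion free sheaves of rank one and given degree. In particular $\overline J(\Gamma)$ is irreducible, and its dimension is the arithmetic genus.

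\begin{Proposition}\label{prop:fiber}
The form $\Theta_F$ vanishes on every smooth subvariety of a fiber of $s$. Every fiber of $s$ has dimension at most $p$.
\end{Proposition}

\begin{proof}
First let $G$ be a family of torsion free sheaves of rank one on a fixed integral curve $\Gamma$ disjoint from $D$. We claim that $\Theta_G=0$. For line bundles the Yoneda product in \eqref{eq:Theta} factors through $H^2(\Gamma,\cO_\Gamma)=0$. By density, the form vanishes on a resolution $\widetilde J$ of $\overline J(\Gamma)$. Any morphism $Y\to\overline J(\Gamma)$ lifts to $\widetilde J$ after a dominant base change, so the claim follows from (M1).

Now let $Y\subset\cU$ be a smooth irreducible subvariety on which $X$ is constant. Consider the geometric generic member of the family $F|_Y$. Choose composition series at the generic points of $X$ and saturate them. This gives a filtration whose quotients are torsion free of rank one on components of $X$. After a dominant \'etale base change, it spreads out to a filtration of the family with flat quotients of the same kind. By (M2) and the claim, $\Theta_F|_Y=0$. The bound on the dimension follows because $\Theta_F$ is nondegenerate on $\cR$.
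\end{proof}

\section{Integrality of the general spectral curve}\label{sec:integral}

An irreducible solution can have a reducible or non-reduced spectral curve. We show that this does not happen on a whole component of $\cR$. In the next three lemmas we fix $M\in\cU$, with its sheaf $F$ and curve $X$.

\subsection{Numerical consequences of stability}

\begin{Lemma}\label{lem:conn}
Let $X=X'+X''$, where $X'$ and $X''$ are nonzero effective divisors without common components. Then $X'\cdot X''\ge2$.
\end{Lemma}

\begin{proof}
Suppose that one of them, say $X''$, is exceptional. Then $X''^2$ is negative, and it is even because $K_S\cdot X''=0$. By \eqref{eq:exc}, $X'\cdot X''=X\cdot X''-X''^2\ge2$.

Otherwise let $F'$ and $F''$ be the largest subsheaves of $F$ supported on $X'$ and on $X''$. Their direct images are nonzero proper subsheaves of $F_0$. Hence $\chi(F')\le\chi(\sigma_*F')\le-1$, and likewise for $F''$. By purity $F'\cap F''=0$, so $T=F/(F'\oplus F'')$ has finite length at least $2$. Then $T\otimes T$ also has length at least $2$: either $T$ is cyclic at every point and $T\otimes T\simeq T$, or it needs two generators at some point.

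The sheaves $F/F''$ and $F/F'$ are pure, with cycles $X'$ and $X''$. They have locally free resolutions of length one, so their $\mathcal Tor_1$ is a finite length subsheaf of a pure sheaf and vanishes. Thus $(F/F'')\otimes(F/F')$ has length $X'\cdot X''$. This sheaf surjects onto $T\otimes T$.
\end{proof}

\begin{Lemma}\label{lem:nef}
If $X$ is not integral, then $\Gamma\cdot X\ge0$ for every component $\Gamma$ of $X$.
\end{Lemma}

\begin{proof}
Suppose $\Gamma\cdot X<0$. By \eqref{eq:exc}, $\Gamma$ is not exceptional. Also $\Gamma^2<0$, so $\Gamma\simeq\BP^1$ and $\Gamma^2=-2$ by Lemma \ref{lem:curve}. Put $G=\cO_\Gamma(-1)$. Riemann--Roch gives $\chi(G,F)=-\Gamma\cdot X>0$. By Serre duality there is a nonzero map $G\to F$ or $F\to G$. It is nonzero at the generic point of $\Gamma$, so it induces a nonzero map between $\sigma_*G$ and $F_0$.

The sheaf $\sigma_*G$ is stable, since it has $\chi=0$ and is torsion free of rank one on an integral curve. Hence $F_0\simeq\sigma_*G$, and $X=\Gamma+X''$ with $X''$ exceptional and nonzero. Lemma \ref{lem:conn} gives $\Gamma\cdot X=-2+\Gamma\cdot X''\ge0$, a contradiction.
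\end{proof}

\begin{Lemma}\label{lem:genus}
Suppose that $X=\sum_a\mu_a\Gamma_a$ is not integral, where the $\Gamma_a$ are distinct integral curves of arithmetic genera $\gamma_a$. Then one of the following holds:
\begin{enumerate}
\item $\sum_a\gamma_a\le p-1$;
\item $p=1$ and $X=\mu\Gamma$, where $\mu\ge2$ and $\Gamma$ is a singular member of a base point free pencil.
\end{enumerate}
\end{Lemma}

\begin{proof}
Assume first that $X$ is not a multiple of a single curve of arithmetic genus one. We claim that
\begin{equation}\label{eq:term}
\mu_a\Gamma_a\cdot X\ge2\gamma_a\quad\text{for all }a .
\end{equation}
For $\gamma_a=0$ this is Lemma \ref{lem:nef}. For $\gamma_a\ge1$ write
$$
\mu_a\Gamma_a\cdot X=\mu_a^2(2\gamma_a-2)+\mu_a\Gamma_a\cdot(X-\mu_a\Gamma_a).
$$
If $X$ has another component, the last term is at least $2$ by Lemma \ref{lem:conn}. If not, then $\mu_a\ge2$ and $\gamma_a\ge2$, and the first term is already at least $2\gamma_a$. This proves \eqref{eq:term}. Summing over $a$ gives $2p-2\ge2\sum\gamma_a$, which is (1).

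Now let $X=\mu\Gamma$ with $\mu\ge2$ and $\Gamma$ of arithmetic genus one. Then $\Gamma^2=0$ and $p=1$. By Lemma \ref{lem:curve}, $|\Gamma|$ is a base point free pencil, so $\Gamma$ is a fiber of a morphism $S\to\BP^1$. A local parameter on the base acts nilpotently on $F$, hence by zero by Proposition \ref{prop:F}, (2). If $\Gamma$ were smooth, $F$ would be a vector bundle of rank $\mu$ and degree $0$ on an elliptic curve. By \cite{At} it would have a nonzero proper subbundle with $\chi\ge0$, contrary to the stability of $F_0$. So (2) holds.
\end{proof}

\subsection{The map to the relative Picard variety}

Let $\cB\subset|\cL|$ be the open set of geometrically integral members disjoint from $D$, and let $\cX\to\cB$ be the universal curve. Write $\Pic^d=\Pic^d_{\cX/\cB}$. Let $\cR^\circ\subset\cR$ be the open set on which $X$ lies in $\cB$ and $F$ is a line bundle on $X$.

\begin{Theorem}\label{thm:pic}
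The set $\cR^\circ$ is dense in $\cR$, and $\dim|\cL|=p$. The assignment $M\mapsto(X,F)$ defines an open immersion over $K$
$$
\Phi:\cR^\circ\lra\Pic^{p-1}.
$$
In particular $\cR$ is geometrically irreducible.
\end{Theorem}

\begin{proof}
Components of members of $|\cL|$ have bounded degree, so they lie in finitely many classes of $\Pic S_{\Kb}$. By Lemma \ref{lem:curve}, the curves in case (1) of Lemma \ref{lem:genus} form a set of dimension at most $p-1$. The curves in case (2) are finite in number, by generic smoothness, and there $p=1$. By Proposition \ref{prop:fiber}, the locus in $\cR$ where $X$ is not integral therefore has dimension at most $2p-1$.

Since $\cR$ has pure dimension $2p$, the set $\cB$ is not empty. By \eqref{eq:num} and Lemma \ref{lem:curve}, its members have arithmetic genus $p$ and $\dim|\cL|=p$. For $X\in\cB$ the fiber $s^{-1}(X)$ maps injectively to $\overline J(X)$, by Proposition \ref{prop:F}, (1). The sheaves in $\overline J(X)$ which are not invertible form a set of dimension at most $p-1$. Hence $\dim(\cR\setminus\cR^\circ)\le2p-1$, and $\cR^\circ$ is dense.

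The family $F$ defines an invariant morphism from the preimage of $\cR^\circ$ in $\cU$ to $\Pic^{p-1}$, and this descends to $\Phi$. It is injective on geometric points. The target is smooth and geometrically irreducible of dimension $2p$. In characteristic $0$, each geometric component of $\cR^\circ$ is thus mapped birationally to the target, and so by an open immersion by Zariski's main theorem. Two components would have intersecting images, so there is only one.
\end{proof}

This proves Theorem \ref{thm:sphere}, (1) and Theorem \ref{thm:spectral}, (1).

\section{Rationality of $\cR_0(\bC)$ and proof of Theorem \ref{thm:sphere}}\label{sec:rat}

\subsection{Two lemmas}

Let $\cX^p$ denote the $p$-fold fiber product of $\cX$ over $\cB$. It is geometrically integral of dimension $2p$.

\begin{Lemma}\label{lem:abel}
The projection $\cX^p\to S^p$ is birational. The rule $(X,Z)\mapsto\cO_X(Z)$ induces a birational map $\Sym^pS\dashrightarrow\Pic^p$ over $K$.
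\end{Lemma}

\begin{proof}
Let $X\in\cB$, and let $Z$ be the sum of $p$ general points of $X$. Since $X$ is integral and $h^0(K_X)=p$,
\begin{equation}\label{eq:nonspecial}
H^0(X,K_X(-Z))=0 .
\end{equation}
As $\cL|_X\simeq K_X$, a section of $\cL$ which vanishes on $Z$ vanishes on $X$. So $X$ is the only member of $|\cL|$ through $Z$. By Riemann--Roch, \eqref{eq:nonspecial} also gives $h^0(\cO_X(Z))=1$. Thus $\cX^p\to S^p$ and $\cX^p/\mathfrak S_p\dashrightarrow\Pic^p$ are generically injective. All these varieties have dimension $2p$, so both maps are birational.
\end{proof}

\begin{Lemma}\label{lem:descent}
Let $K'\supset K$ be a field and $X\in\cB(K')$. Let $L$ be a line bundle on $X$, defined over $K'$, whose class lies in $\Phi(\cR^\circ)$. Then $(X,L)$ comes from a point of $\cU(K')$.
\end{Lemma}

\begin{proof}
The bundle $\pi_*\sigma_*L$ on $\BP^1_{K'}$ has no cohomology, so it is isomorphic to $\cO(-1)^{\oplus n}$ over $K'$. Multiplication by $w$ becomes a matrix polynomial with coefficients in $K'$. Over the algebraic closure of $K'$ this is the polynomial \eqref{eq:P} of some point $M$ of $\cU$. By Lemma \ref{lem:unique}, $M$ is fixed by the Galois group.
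\end{proof}

\subsection{Proof of Theorem \ref{thm:sphere}, (2) and (3)}

\begin{proof}
(2) Let $f\in K[x]$ be irreducible and $r\ge1$. The sum of the divisors $e_{i,\xi,j}$ with $f(\xi)=0$ and $j\le r$, for a fixed $i$, is defined over $K$. By \eqref{eq:num} its intersection number with $\cL$ is $\dim\ker f(M_i)^r$. These integers have greatest common divisor $h(\bC)=1$. So there is a line bundle $H$ on $S$, defined over $K$, with $H\cdot\cL=1$.

Tensoring with $H$ identifies $\Pic^{p-1}$ with $\Pic^p$. By Theorem \ref{thm:pic} and Lemma \ref{lem:abel}, the relation
\begin{equation}\label{eq:coord}
F\otimes H\simeq\cO_X(Z)
\end{equation}
defines a birational map $\cR\dashrightarrow\Sym^pS$ over $K$.

Write $Z=\sum_a(z_a,w_a)$. The function field of $\Sym^pS$ is generated by $2p$ elements: the non-leading coefficients of $\prod_a(z-z_a)$, and the coefficients of the polynomial of degree less than $p$ which takes the value $w_a$ at $z_a$. Hence $\cR$ is rational over $K$.

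The line bundle $\cO_X(Z)\otimes H^{-1}$ is defined over this function field. By Lemma \ref{lem:descent}, the principal bundle $\cU\to\cR$ has a rational section. So $\cU$ is birational to $\cR\times PGL_n$, and is rational as well.

(3) The line bundle $H_0=\sigma^*\pi^*\cO(1)$ has degree $n$ on $X$. Using Lemma \ref{lem:abel}, define
\begin{equation}\label{eq:psi}
\psi:S^p\dashrightarrow\Pic^{p-1},\qquad
(x_1,\dots,x_p)\mapsto\cO_X(x_1+\dots+x_{p-1}+nx_p)\otimes H_0^{-1},
\end{equation}
where $X$ is the member of $|\cL|$ through the $x_a$. Fix $X$ and move $x_a$ along it. The resulting tangent vector in $H^1(\cO_X)=H^0(K_X)^\vee$ is a nonzero multiple of evaluation at $x_a$. By \eqref{eq:nonspecial} these $p$ vectors are independent, so $\psi$ is dominant. Hence $\cR$ is unirational over $K$.

By Lemma \ref{lem:descent} with $K'=K(S^p)$, the map $\Phi^{-1}\circ\psi$ lifts to $\cU$. This gives a dominant map $S^p\times PGL_n\dashrightarrow\cU$.
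\end{proof}

\section{Symplectic structure and proof of Theorem \ref{thm:spectral}}\label{sec:symp}

\subsection{Comparison of the two forms}

Put $N_i=M_1\cdots M_i$. A tangent vector to $\cU$ at $M$ is a tuple $a=(a_i)$ with $a_i=[u_i,M_i]$, such that the matrices $\tilde a_i=N_{i-1}a_iN_i^{-1}$ have sum zero. Here, and in the rest of this section, brackets denote the Lie bracket. If $b$ is another tangent vector, with $b_i=[v_i,M_i]$, the cup product on parabolic cohomology is
\begin{equation}\label{eq:omega}
\omega(a,b)=\sum_i\Tr(u_ib_iM_i^{-1})+\sum_{i<j}\Tr(\tilde a_i\tilde b_j).
\end{equation}
It defines a closed nondegenerate $2$-form on $\cR$; see \cite{GHJW}.

\begin{Lemma}\label{lem:prop}
There is a nowhere vanishing function $\lambda$ on $\cR$ with $\Theta_F=\lambda\omega$.
\end{Lemma}

\begin{proof}
We show that $\omega(a,b)=0$ implies $\Theta_F(a,b)=0$. Every tangent vector is then an eigenvector of $\omega^{-1}\Theta_F$, so this operator is a scalar. The scalar is nonzero because $\Theta_F$ is nondegenerate.

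For matrices $y_i$ to be chosen, put
$$
G_i=\begin{pmatrix}1&u_i&y_i\\0&1&v_i\\0&0&1\end{pmatrix},\qquad
\mathbf M_i=G_i\,(M_i\oplus M_i\oplus M_i)\,G_i^{-1}
=\begin{pmatrix}M_i&a_i&*\\0&M_i&b_i\\0&0&M_i\end{pmatrix}.
$$
The corner entry is $[y_i,M_i]-a_iv_i$. The product $\mathbf M_1\cdots\mathbf M_k$ differs from the identity only in its corner entry, and multiplying out shows that the trace of this entry is \eqref{eq:omega}. The $y_i$ contribute $\sum_iN_{i-1}[y_i,M_i]N_i^{-1}$ to it. By irreducibility this sum ranges over all matrices of trace zero. So if $\omega(a,b)=0$, we can arrange that $\mathbf M_1\cdots\mathbf M_k=1$.

The construction of \eqref{eq:F0} and \eqref{eq:F} does not use irreducibility. Applied to $\mathbf M$ it gives a sheaf $\mathbf F$ on the same surface $S$, since the Jordan blocks of $\mathbf M_i$ are those of $M_i$ taken three times. At each center the map is block triangular, and its corank is the sum of the coranks of the three diagonal blocks. So the graded pieces of its kernel are the kernels of these blocks, and the elementary transformation is compatible with the filtration.

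Thus $\mathbf F$ has a filtration with three quotients equal to $F$. The two subquotients of length two come from the tuples $M+\epsilon a$ and $M+\epsilon b$ over the dual numbers, so their extension classes are $\kappa(a)$ and $\kappa(b)$. The existence of $\mathbf F$ implies that the Yoneda product of these classes vanishes. Hence $\Theta_F(a,b)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spectral}, (2) and (3)}

\begin{proof}
The general fiber of $s$ has dimension $p$ by Theorem \ref{thm:pic}. So (2) follows from Proposition \ref{prop:fiber} and Lemma \ref{lem:prop}.

For (3) we use the birational map \eqref{eq:coord}, and compute on a dense open subset of $S^p$. There we have an exact sequence of flat families
$$
0\lra\cO_X\lra\cO_X(Z)\lra\bigoplus_a\cO_X(Z)|_{x_a}\lra0,\qquad x_a=(z_a,w_a).
$$
The sheaf $\cO_X$ is resolved by the complex $\cL^{-1}\to\cO_S$. Its Kodaira--Spencer classes are represented by sections of $\cL$, viewed as endomorphisms of degree one of this complex. The composite of two such endomorphisms is zero, so $\Theta_{\cO_X}=0$. By (M1)--(M3),
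$$
\Theta_F=\varepsilon\sum_a\frac{dz_a}{z_a}\wedge\frac{dw_a}{w_a}.
$$
In particular $\Theta_F$ is closed, and Lemma \ref{lem:prop} gives $d\lambda\wedge\omega=0$. If $2p\ge4$, this forces $d\lambda=0$. The constant $c=\varepsilon/\lambda$ lies in $K$, because it is the ratio of two forms defined over $K$.
\end{proof}

\section{The case of positive genus and proof of Theorem \ref{thm:genus}}\label{sec:genus}

We need two published results.
\begin{enumerate}
\item[(a)] For generic $\bC$, the variety $\cR_g(\bC)$ is geometrically irreducible if it is not empty. See \cite{HLR} for semisimple classes and \cite{Le} in general.
\item[(b)] Let $A$ be a non-scalar invertible $n\times n$ matrix over a field, and let $\alpha_j,\alpha'_j$ ($1\le j\le n$) be elements of the field with $\prod\alpha_j\alpha'_j=\det A$. Then $A$ is the product of a matrix with eigenvalues $\alpha_j$ and a matrix with eigenvalues $\alpha'_j$ \cite{So}.
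\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
We cut the surface along $g$ disjoint circles. Putting $A'_j=B_jA_j^{-1}B_j^{-1}$, we can write \eqref{eq:rel} as
\begin{equation}\label{eq:cut}
A_1A'_1\cdots A_gA'_g\,M_1\cdots M_k=1 .
\end{equation}
Let $Q\subset\BA^{gn}$ be the space of $g$-tuples of monic separable polynomials of degree $n$ with nonzero constant term. Consider the absolutely irreducible solutions of \eqref{eq:cut} in which $A_j$ and $A_j'^{-1}$ have the same separable characteristic polynomial for every $j$. Let $\cY$ be their quotient by $PGL_n$.

The morphism $\cY\to Q$ is smooth, since the regular semisimple classes form a smooth family and the equation \eqref{eq:cut} is a submersion along its fibers. The generic fiber is a character variety $\cR_0(\bC')$ over $K'=K(Q)$. Here $\bC'$ consists of $\bC$ and the classes of $g$ companion matrices and their inverses. By Definition \ref{def:index}, the index of $\bC'$ over $K'$ divides $h(\bC)$.

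We check that $\cR_0(\bC')$ is not empty. The $gn$ eigenvalues of the companion matrices are algebraically independent over $\Kb$. In a relation violating genericity they would have to cancel, leaving such a relation for $\bC$. So $\bC'$ is generic, and taking determinants on an invariant subspace shows that every solution is irreducible. Since some $C_i$ is not scalar, we can choose the $M_i$ with non-scalar product. Put $A'_j=A_j^{-1}$ for $j\ge2$. Then (b) provides $A_1$ and $A'_1$ over the algebraic closure of $K'$.

By Theorem \ref{thm:sphere} over $K'$, the generic fiber of $\cY\to Q$ is geometrically irreducible and unirational over $K'$, possibly a point. It is rational over $K'$ if $h(\bC)=1$. As $K'$ is purely transcendental over $K$, the variety $\cY$ is unirational over $K$, and rational over $K$ if $h(\bC)=1$.

It remains to recover the $B_j$. The equations $A'_jB_j=B_jA_j^{-1}$ are linear, and each has an $n$-dimensional space of solutions. They define a $PGL_n$-equivariant vector bundle of rank $gn$, which descends to $\cY$. The locus where all $B_j$ are invertible is a dense open subset of its total space, and it is an open subset of $\cR_g(\bC)$. By (a), $\cR_g(\bC)$ is birational to $\cY\times\BA^{gn}$ over $K$.
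\end{proof}

\section{List of notation}

\begin{center}
\begin{tabular}{lll}
Notation & Meaning & Place\\[2pt]
$\cU_g(\bC)$, $\cR_g(\bC)$ & irreducible solutions and their quotient & \eqref{eq:rel}\\
$p$ & half the dimension & \eqref{eq:p}\\
$h(\bC)$ & index & Definition \ref{def:index}\\
$P(z)$ & matrix polynomial of a solution & \eqref{eq:P}\\
$F_0$, $F$ & sheaves on $S_0$ and on $S$ & \eqref{eq:F0}, \eqref{eq:F}\\
$\cL$ & class of the spectral curves & \eqref{eq:L}\\
$\Theta_G$ & Mukai form & \eqref{eq:Theta}\\
$\Phi$ & map to the relative Picard variety & Theorem \ref{thm:pic}\\
$\omega$ & symplectic form of $\cR_0(\bC)$ & \eqref{eq:omega}
\end{tabular}
\end{center}

\end{document}
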